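\documentclass[reqno,oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sym}{\mathrm{Sym}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\title{The Poisson boundary and exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely generated group of exponential growth on which every probability measure with a finite first moment, possibly non-symmetric and possibly degenerate, has a trivial Poisson boundary. This answers a question of Bartholdi and Erschler. The group is an explicit periodic permutational wreath product. We also prove that every moment condition weaker than the first moment is satisfied by a measure with a non-trivial Poisson boundary on some group of subexponential growth. Hence there is no moment condition under which non-trivial Poisson boundaries characterize exponential growth.
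\end{abstract}
\maketitle

\section{Introduction}

A bounded harmonic function on Euclidean space is constant, whereas the hyperbolic plane, where the area of balls grows exponentially, carries many non-constant ones. This paper is about how far this link between growth and harmonic functions goes for finitely generated groups. Fix such a group $G$, with a word length $|\cdot|$, and a probability measure $\mu$ on it. We call $F:G\to\R$ \emph{$\mu$-harmonic} when $F(x)=\sum_g F(xg)\mu(g)$ at all $x\in G$. Bounded $\mu$-harmonic functions are represented by the \emph{Poisson boundary} of the random walk $w_n=g_1\cdots g_n$, whose increments are independent with law $\mu$; see \cite{KV83}. We will only need to know when this boundary is trivial.

\begin{defn}
The Poisson boundary of $(G,\mu)$ is \emph{trivial}, and $\mu$ is \emph{Liouville}, if all bounded $\mu$-harmonic functions are constant on the subgroup generated by the support of $\mu$.
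\end{defn}

We say that $\mu$ is \emph{symmetric} if $\mu(g)=\mu(g^{-1})$ for all $g$, and \emph{non-degenerate} if $G$ is the semigroup generated by its support. Given $\psi:\mathbb N\to[0,\infty)$, the \emph{$\psi$-moment} of $\mu$ is $\sum_g\mu(g)\psi(|g|)$. The \emph{first moment} corresponds to $\psi(r)=r$.

Growth enters through the entropy $H(\mu)\coloneqq-\sum_g\mu(g)\log\mu(g)$. By the work of Avez \cite{Ave74}, Derriennic \cite{Der80} and Kaimanovich--Vershik \cite{KV83}, a measure of finite entropy is Liouville exactly when $H(\mu^{*n})=o(n)$. A basic consequence is the implication
\begin{equation}\label{eq: avez}
\text{subexponential growth}\ \Longrightarrow\ \text{all measures with a finite first moment are Liouville.}
\end{equation}

The search for a converse began with Kaimanovich and Vershik \cite[p.~466]{KV83}. They conjectured that every group of exponential growth has a symmetric non-Liouville measure, and suggested that it also has a finitely supported one if symmetry is dropped. The conjecture was proved in \cite{FHTV19} for all finitely generated groups that are not virtually nilpotent, so this property does not single out exponential growth. The suggestion was disproved by Bartholdi and Erschler \cite{BE17}. They asked whether exponential growth can be characterized by the non-triviality of the boundary for a suitable class of measures, and specifically whether there is a counterexample to the converse of \eqref{eq: avez} \cite[Question 1.1]{BE17}. This problem is recalled by Frisch and Silva \cite[Subsection 1.2]{FS23} in their study of heavy-tailed random walks on wreath products.

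\subsection{Main results}

Our first theorem shows that the converse of \eqref{eq: avez} is false. For $r\ge1$, let $\log^*r$ be the least $j\ge1$ such that the $j$-fold iterated logarithm of $r$ is at most $1$.

\begin{thm}\label{thm: main}
There is a finitely generated group $W$ of exponential growth on which every probability measure with a finite first moment has a trivial Poisson boundary. More generally, the Poisson boundary of $(W,\mu)$ is trivial whenever
\begin{equation}\label{eq: logstar}
\sum_{g\ne e}\mu(g)\frac{|g|}{\log^*|g|}<\infty.
\end{equation}
The group $W$ is periodic, residually finite, and generated by four involutions.
\end{thm}

The measure is not assumed to be symmetric or non-degenerate, and in \eqref{eq: logstar} it may have infinite entropy.

One could hope to recover a characterization of exponential growth by allowing heavier tails. Our second theorem shows that \eqref{eq: avez} then breaks down, however slight the weakening.

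\begin{thm}\label{thm: subexp}
Let $\psi:\mathbb N\to[0,\infty)$ be non-decreasing, with $\liminf_{r\to\infty}\psi(r)/r=0$. Then some finitely generated group of subexponential growth carries a symmetric, non-degenerate probability measure of finite entropy that has a finite $\psi$-moment, for every word length, and a non-trivial Poisson boundary.
\end{thm}

Together, the two theorems rule out every moment condition.

\begin{cor}\label{cor: no characterization}
There is no non-decreasing function $\psi:\mathbb N\to[0,\infty)$ such that the finitely generated groups of exponential growth are exactly those that carry a probability measure with a finite $\psi$-moment and a non-trivial Poisson boundary. This remains true if the measures are also required to be symmetric, non-degenerate or of finite entropy.
\end{cor}

The groups in both theorems are permutational wreath products (Subsection \ref{sub: wreath}). Our last result says that for constructions of this kind, Condition \eqref{eq: logstar} is optimal up to a power of the logarithm.

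\begin{thm}\label{thm: lower}
Let $A$ be a non-trivial finite group, and let $B$ be a finitely generated group acting transitively on a set $X$ with linearly growing inverted orbits. Then $A\wr_XB$ carries a symmetric, non-degenerate probability measure $\mu$ with a non-trivial Poisson boundary such that
\[
\sum_g\mu(g)\frac{|g|}{\log^{2+\varepsilon}(|g|+2)}<\infty\quad\text{for every }\varepsilon>0.
\]
This applies to the group of Theorem \ref{thm: main}. It also applies whenever $B$ has subexponential growth and $A\wr_XB$ has exponential growth.
\end{thm}

We do not know whether such a statement holds for general groups.

\begin{question}
Does every group of exponential growth carry a measure with a non-trivial Poisson boundary and with finite moments of all orders less than $1$?
\end{question}

\subsection{Background}

The difficulty in Theorem \ref{thm: main} is that the usual sources of exponential growth also produce non-trivial boundaries. This is so for non-amenability and for free subsemigroups. Earlier examples deal with smaller classes of measures.
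\begin{itemize}
\item[--] On $\Z/2\Z\wr\Z$, symmetric measures with a finite first moment are Liouville, but a drift in the base group gives finitely supported measures that are not \cite[Section 6]{KV83}.
\item[--] Taking the infinite dihedral group as the base removes the drift of non-degenerate measures, but not that of degenerate ones; see the introduction of \cite{BE17}.
\item[--] Let $B$ be the first Grigorchuk group and $X$ one of its orbits on the boundary of the binary tree. Then $\Z/2\Z\wr_{X\times X}(B\times B)$ has exponential growth, and all its finitely supported measures are Liouville \cite[Theorem A]{BE17}. It has a symmetric non-Liouville measure with a finite first moment, and that measure is used in \cite{BE17} to prove exponential growth.
\end{itemize}
On the side of Theorem \ref{thm: subexp}, the first non-Liouville measures on groups of subexponential growth are due to Erschler \cite{Ers04}. In that paper and in \cite{EZ20}, the tails of such measures give lower bounds for the growth of Grigorchuk groups.

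Our groups are defined by recursions on rooted trees, in the tradition of \cite{Gri84}, and their growth is studied through inverted orbits as in \cite{BE12}. Estimating random walks through sections goes back to \cite{BV05,Kai05}. It is combined with the recurrence of Schreier graphs in \cite{AAMV16}, for symmetric finitely supported measures. The idea that periodicity can replace symmetry comes from the centered random walks of \cite{Mat06}, and is used for finitely supported measures in \cite{BE17}. The main new ingredient here is a periodic group whose inverted orbits grow linearly on a Schreier graph with cutsets of bounded size. In the two-dimensional example of \cite{BE17} the cutsets are unbounded, which leaves room for a transient walk with a finite first moment.

\subsection{Sketch of the proof of Theorem \ref{thm: main}}

\begin{enumerate}
\item We work with finite Schreier graphs of a free product $P*Q$ of two finite groups, with one marked vertex for each factor. When a word is read, all vertices move, and each letter is collected by the one that stands on the corresponding mark. This splits the word into shorter words, its sections. Iterating along a sequence of graphs defines a group.
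\item We take the graphs to be ladders, with the marks on different rails and at opposite ends. A word keeps its length only if the vertices change rails between one mark and the other.
\item A word whose period is short compared with the ladder fails to do this. Its sections are shorter, and so the group is periodic (Proposition \ref{prop: periodic}).
\item A word that changes rails once per round trip succeeds for all but six vertices. These losses are summable over the levels, and so the growth is exponential (Proposition \ref{prop: growth}).
\item The entropy of a random walk is controlled by the number of passages from one mark to the other, and each passage crosses many cuts of bounded size. An increment contributes at most its length to this flow, so that the long increments contribute little. The short ones have bounded order, and an energy estimate shows that their net contribution is small too (Proposition \ref{prop: entropy}).
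\end{enumerate}

\subsection{Organization}
Section \ref{sec: prelim} collects facts on wreath products and entropy. In Section \ref{sec: setup} we define $W$ and prove that it is periodic and has exponential growth. The entropy estimate is the subject of Section \ref{sec: entropy}. Theorems \ref{thm: main} and \ref{thm: lower} are proved in Section \ref{sec: proofs}, and Theorem \ref{thm: subexp} and Corollary \ref{cor: no characterization} in Section \ref{sec: subexp}.

\section{Preliminaries}\label{sec: prelim}

All actions are on the right. If a group acts on a set $X$ and $f:X\to\R$, we write $f^g(x)\coloneqq f(xg)$. Norms and inner products refer to the counting measure.

\subsection{Permutational wreath products}\label{sub: wreath}

Let $A$ be a non-trivial finite group, and let a finitely generated group $B$ act transitively on a set $X$ with base point $o$. The group $A\wr_XB$ consists of the pairs $(\varphi,g)$, where $g\in B$ and $\varphi:X\to A$ is a finitely supported \emph{lamp configuration}, with the product
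\[
(\varphi,g)(\varphi',g')=\big(x\mapsto\varphi(x)\varphi'(xg),\ gg'\big).
\]
We identify $A$ with the configurations supported at $o$, and generate $A\wr_XB$ by $A$ and a finite symmetric generating set $S_B$ of $B$. Multiplying $(\varphi,g)$ on the right by an element of $A$ changes $\varphi$ only at $og^{-1}$.

The \emph{inverted orbit} of a word $s_1\cdots s_n$ over $S_B$ is $\{o(s_1\cdots s_i)^{-1}\mid 0\le i\le n\}$. Let $\Delta(n)$ be its largest size among words of length $n$. We say that \emph{inverted orbits grow linearly} if $\limsup\Delta(n)/n>0$. The next two lemmas are variants of arguments in \cite{BE12,BE17,KV83}.

\begin{lem}\label{lem: inverted}
If inverted orbits grow linearly, then $A\wr_XB$ has exponential growth. The converse holds if $B$ has subexponential growth.
\end{lem}
\begin{proof}
Take a word that realizes $\Delta(n)$, and choose one index for each point of its inverted orbit. Inserting arbitrary elements of $A$ at these indices gives $|A|^{\Delta(n)}$ distinct elements of length at most $2n+1$. This proves the first claim.

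Suppose now that $\Delta(n)=o(n)$. Fix $r$, and let $v(r)$ be the size of the ball of radius $r$ in $B$. An element of length at most $jr$ is a product $(\varphi_1,g_1)\cdots(\varphi_j,g_j)$ of elements of length at most $r$. Its configuration is supported on the points $ou(g_1\cdots g_i)^{-1}$ with $|u|\le r$ and $0\le i<j$. For fixed $u$, the images of these points under $u^{-1}$ lie in the inverted orbit of $(ug_1u^{-1})\cdots(ug_ju^{-1})$. So there are at most $v(r)^j|A|^{v(r)\Delta(3jr)}$ such elements. The exponential growth rate of $A\wr_XB$ is therefore at most $v(r)^{1/r}$, for every $r$.
\end{proof}

\subsection{Random walks and the Poisson boundary}

For a finite measure $\nu$ on $B$ and a finitely supported $f:X\to\R$, put $\mathcal E_\nu(f)\coloneqq\sum_g\nu(g)\|f^g-f\|_2^2$.

\begin{lem}\label{lem: transient}
Let $\nu$ be a finite symmetric measure whose support generates $B$. Suppose that there is $C$ such that $f(o)^2\le C\mathcal E_\nu(f)$ for all finitely supported $f$. Let $\mu$ be the probability measure on $A\wr_XB$ proportional to $\nu+\sum_{\alpha\in A}\delta_\alpha$. Then $\mu$ is symmetric and non-degenerate, and its Poisson boundary is non-trivial.
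\end{lem}
\begin{proof}
The first two properties are clear. The chain $ow_n$ on $X$ is irreducible and has symmetric transition probabilities. The hypothesis says that $o$ has positive capacity, which is equivalent to transience \cite[Theorem 2.12]{Woe00}. The lamp at $o$ can change only when $ow_n=o$, so it almost surely has a limit value. This limit is not deterministic, since a first increment $\alpha\in A$ translates its law by $\alpha$. The probability that it takes a suitable value, as a function of the starting point of the walk, is a non-constant bounded harmonic function.
\end{proof}

\subsection{Entropy}

We use two standard facts; see \cite{CT06}. First, a prefix-free code over $D$ symbols has at most $D^m$ words of length at most $m$, and the entropy of a random codeword is at most $\log D$ times its expected length. Second, for finitely supported $\mu$, the difference $H(\mu^{*(m+1)})-H(\mu^{*m})$ is the $\mu$-average of the relative entropy of $g\mu^{*m}$ with respect to $\mu^{*(m+1)}$. Pinsker's inequality then gives
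\begin{equation}\label{eq: pinsker}
H(\mu^{*(m+1)})-H(\mu^{*m})\ge\frac12\sum_g\mu(g)\big\|g\mu^{*m}-\mu^{*(m+1)}\big\|_1^2.
\end{equation}

\section{Setup and the ladder group}\label{sec: setup}

\subsection{Blocks and sections}

Let $P=\{e,a,z,az\}$ and $Q=\{e,b,c,d\}$ be two copies of $(\Z/2\Z)^2$, so that $d=bc$. Put $\Gamma\coloneqq P*Q$ and $\Gamma_0\coloneqq\langle a,b,c\rangle$. The six non-trivial elements of $P\cup Q$ are called \emph{letters}, and $|\cdot|$ is the corresponding word length.

\begin{defn}
A \emph{block} is a finite set $Y$ with a transitive action of $\Gamma$ in which $z$ acts trivially, together with two distinct marked points: a point $p$ fixed by $P$ and a point $q$ fixed by $Q$.
\end{defn}

When a word $s_1\cdots s_m$ is read, a point $y\in Y$ travels through the positions $y,ys_1,ys_1s_2,\ldots$. We say that it \emph{collects} the letter $s_i$ if $s_i\in P$ and its current position is $p$, or if $s_i\in Q$ and its current position is $q$. Each letter is collected by exactly one point, and that point does not move at that step.

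The \emph{section} $g[y]\in\Gamma$ of $g=s_1\cdots s_m$ at $y$ is the product, in order, of the letters that $y$ collects. Two consecutive letters from the same factor are collected by the same point, so $g[y]$ does not depend on the word chosen for $g$. We have
\begin{equation}\label{eq: cocycle}
(gh)[y]=g[y]\,h[yg]\qquad\text{and}\qquad\|g\|_Y\coloneqq\sum_{y\in Y}|g[y]|\le|g|.
\end{equation}

\begin{lem}\label{lem: lift}
For each $y\in Y$ there is $u_y\in\Gamma_0$ with $pu_y=y$ and $u_y[p]=e$. There is an endomorphism $\lambda_Y$ of $\Gamma$, mapping $\Gamma_0$ into itself, such that $p\lambda_Y(g)=p$ and $\lambda_Y(g)[p]=g$ for all $g$.
\end{lem}
\begin{proof}
Let $u_y$ be a shortest word in $a,b,c,d$ that takes $p$ to $y$. The point moves at every step, so it collects nothing. Define $\lambda_Y(s)=s$ for $s\in P$ and $\lambda_Y(s)=u_qsu_q^{-1}$ for $s\in Q$, and use \eqref{eq: cocycle}.
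\end{proof}

Given a $\Gamma$-set $X'$, we always let $\Gamma$ act on $Y\times X'$ by
\[
(y,x)g\coloneqq(yg,\ x\,g[y]).
\]
By Lemma \ref{lem: lift}, this action is transitive if the action on $X'$ is. If $Y'$ is a block with marked points $p',q'$, then $Y\times Y'$ is a block with marked points $(p,p')$ and $(q,q')$, and its sections are $g[(y,y')]=(g[y])[y']$. In particular this product is associative.

\subsection{The group associated with a sequence of blocks}

Let $(Y_i)_{i\ge1}$ be blocks with marked points $p_i,q_i$. We write
\[
X_k\coloneqq Y_1\times\cdots\times Y_k,\qquad N_k\coloneqq|X_k|,\qquad\|g\|_k\coloneqq\|g\|_{X_k}.
\]
The actions on the sets $X_k$ define an action on $\prod_iY_i$. Explicitly, a letter from $P$ acts on the first coordinate with $y_i\ne p_i$, a letter from $Q$ acts on the first coordinate with $y_i\ne q_i$, and all other coordinates are unchanged. By Lemma \ref{lem: lift} applied to $X_k$, the orbit $X$ of $o\coloneqq(p_1,p_2,\ldots)$ consists of the sequences that eventually agree with $o$.

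\begin{defn}
Let $B$ be the image of $\Gamma$ in $\Sym(X)$. The \emph{group associated with} $(Y_i)_{i\ge1}$ is $\Z/2\Z\wr_XB$.
\end{defn}

As $a$ fixes $o$, there is an epimorphism $\pi:\Gamma\to\Z/2\Z\wr_XB$ that sends $a,b,c$ to their images in $B$ and $z$ to the lamp at $o$. We use the word length given by the images of the letters. The associated group is residually finite: summing the lamps over the fibers of $X\to X_k$ defines homomorphisms to the finite groups $\Z/2\Z\wr_{X_k}\Sym(X_k)$, and these separate points.

Let $X^{(k)}$ and $o^{(k)}$ be the orbit and the base point for the sequence $(Y_i)_{i>k}$, so that $X=X_k\times X^{(k)}$ as $\Gamma$-sets.

\begin{lem}\label{lem: coding}
For every $k$, the element $\pi(g)$ is determined by the action of $g$ on $X_k$ and by its sections at the points of $X_k$. There are at most $N_k!\,7^{m+N_k}$ elements $\pi(g)$ with $\|g\|_k\le m$. A random element $g\in\Gamma$ with finitely many values satisfies
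\[
H(\pi(g))\le\log(N_k!)+\big(\E\|g\|_k+N_k\big)\log7.
\]
\end{lem}
\begin{proof}
These data determine the action of $g$ on $X_k\times X^{(k)}$. Let $\varphi_g$ be the lamp configuration of $\pi(g)$, and let $\varphi_g^{(k)}$ be its analogue for $(Y_i)_{i>k}$. The equality $\varphi_g(y,x)=\varphi^{(k)}_{g[y]}(x)$ holds when $g$ is a letter, and passes to products by \eqref{eq: cocycle}. This proves the first claim. For the other two, list the reduced words of the $N_k$ sections, each followed by a separator. This is a prefix-free code over $7$ symbols, and the codeword has length $\|g\|_k+N_k$.
\end{proof}

\subsection{Ladders}

For odd $n$, let $a$ and $b$ act on the segment $I_n\coloneqq\{0,1,\ldots,n-1\}$ by
\begin{equation}\label{eq: segment}
a=(1\ \,2)(3\ \,4)\cdots(n-2\ \ n-1),\qquad b=(0\ \,1)(2\ \,3)\cdots(n-3\ \ n-2).
\end{equation}
Thus $a$ fixes $0$ and $b$ fixes $n-1$. Under an alternating word in $a$ and $b$, a point moves at unit speed until it reaches an end, stays there for one letter, and then moves back.

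\begin{defn}
For odd $n\ge7$, the \emph{ladder} $L_n$ is the block $I_n\times\Z/2\Z$ with $p=(0,0)$ and $q=(n-1,1)$. The letters $a$ and $b$ act on the first coordinate by \eqref{eq: segment}, and
\[
(i,\epsilon)c\coloneqq\begin{cases}(i,\epsilon+1)&\text{if }2\le i\le n-2,\\(i,\epsilon)&\text{otherwise.}\end{cases}
\]
We say that $(i,\epsilon)$ lies \emph{above} $i$ and on \emph{rail} $\epsilon$.
\end{defn}

The set $\{2,\ldots,n-2\}$ is invariant under $b$. Hence $b$ and $c$ commute, and this is indeed an action of $\Gamma$.

\begin{defn}
The \emph{ladder group} $W$ is the group associated with the blocks $Y_k=L_{n_k}$, where $n_k\coloneqq4\cdot k!+3$.
\end{defn}

\subsection{Periodicity}

Let $\ell(g)$ be the least length of a conjugate of $g\in\Gamma$. If $\ell(g)\le1$, then $g^2=e$. Otherwise $\ell(g)=2m$, and $g$ is conjugate to a word $\alpha_1\beta_1\cdots\alpha_m\beta_m$ with letters $\alpha_i\in P$ and $\beta_i\in Q$. If a point $y$ of a block lies in a cycle of $g$ of length $j$, we call $g^j[y]$ a \emph{return section} of $g$.

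\begin{lem}\label{lem: return}
In any block, every return section $g'$ of $g$ satisfies $\ell(g')\le\ell(g)$. In the ladder $L_n$ the inequality is strict if $\ell(g)=2m\ge2$ and $4m$ divides $n-3$.
\end{lem}
\begin{proof}
By \eqref{eq: cocycle}, conjugating $g$ replaces its return sections by conjugates. So we may assume that $|g|=\ell(g)$. The element $g^j[y]=g[y]\,g[yg]\cdots g[yg^{j-1}]$ is the product of the letters collected by $j$ distinct points while $g$ is read. This gives the inequality.

Suppose that equality holds in $L_n$, with $g=\alpha_1\beta_1\cdots\alpha_m\beta_m$. Then the points of one cycle collect all the letters of $g$, and in the above product these letters alternate cyclically between $P$ and $Q$. Hence, when the infinite word $ggg\cdots$ is read, no point collects two letters of the same factor in succession. We show that some point does.

If $\alpha_i=z$ for some $i$, the point at $q$ collects the letters on both sides of $\alpha_i$. If $\beta_i=c$ for some $i$, the point at $p$ collects the letters on both sides of $\beta_i$, since $c$ fixes $p$. In the remaining case the letters act on the first coordinate alternately as $a$ and as $b$. The point that starts at $p$ collects $\alpha_1$ and then travels to the other end. It changes rails once for each $d$ among the $(n-3)/2$ consecutive letters $\beta_i$ that carry it across the edges $\{2,3\},\ldots,\{n-3,n-2\}$. These letters make up an even number of periods, so it arrives at $(n-1,0)$, where it collects nothing. For the same reason it comes back to $(0,0)=p$, where it collects a second letter from $P$.
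\end{proof}

\begin{prop}\label{prop: periodic}
Let $r\ge1$ and $M_r\coloneqq2\cdot N_{2r}!$. Every $w\in W$ with $|w|\le r$ satisfies $w^{M_r}=e$.
\end{prop}
\begin{proof}
Write $w=\pi(g)$ with $|g|\le r$. The return sections of $g$ in $X_k$ are the return sections in $Y_k$ of its return sections in $X_{k-1}$. They all have $\ell\le r$. If $m\le k$, then $4m$ divides $n_k-3$. So at each of the levels $r+1,\ldots,2r$, Lemma \ref{lem: return} lowers $\ell$ unless it is already at most $1$. Thus all return sections of $g$ in $X_{2r}$ have order at most $2$. It follows that $g^{M_r}$ acts trivially on $X_{2r}$ with trivial sections, and Lemma \ref{lem: coding} gives $w^{M_r}=e$.
\end{proof}

\subsection{Exponential growth}

Put $t\coloneqq ab$, and let $L_n^*$ be the set of the $2(n-3)$ points of $L_n$ that are moved by $c$. For $n=2l+1$, consider the following words in $t^{\pm1}$ and $c$:
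\[
T_n(t,c)\coloneqq(t^nc)^2,\qquad C_n(t,c)\coloneqq t^l(t^{-2}\rho)^lt^l,\qquad\text{where }\rho\coloneqq(ctct^{-1})^2.
\]
Each of them has at most $6n$ symbols.

\begin{lem}\label{lem: one level}
The elements $T_n(t,c)$ and $C_n(t,c)$ fix every point of $L_n^*$. Their sections at such a point are $t^{\pm1}$ and $c$, respectively.
\end{lem}
\begin{proof}
The element $t$ preserves the rails and acts on $I_n$ as the cycle
\[
(u_1,\ldots,u_n)\coloneqq(1,3,\ldots,n-2,\ n-1,n-3,\ldots,2,0),
\]
where $u_l=n-2$ and $u_{l+1}=n-1$. Its only non-trivial sections are $a$ at $(u_n,0)$ and $b$ at $(u_l,1)$. So $t^n$ acts trivially, with section $a$ on rail $0$ and section $b$ on rail $1$. On $L_n^*$ the letter $c$ exchanges the rails and has trivial sections. Hence $T_n(t,c)$ fixes $L_n^*$ pointwise, with sections $ab=t$ and $ba=t^{-1}$.

Next, $tct^{-1}=aca$, so that $\rho=(caca)^2$. The element $caca$ preserves the first coordinate. Above each of $n-2$ and $n-1$ it exchanges the two points, with section $c$ at one of them and $e$ at the other. Its remaining sections are trivial; at $p$ the section is $a^2=e$. Thus $\rho$ acts trivially, with section $c$ at the four points above $u_l$ and $u_{l+1}$, and $e$ elsewhere.

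For $1\le i<n$, let $\rho_i\coloneqq t^{l-i}\rho\,t^{i-l}$. The element $t^{l-i}$ carries $u_i,u_{i+1}$ to $u_l,u_{l+1}$ without using the step between $u_n$ and $u_1$. Its sections above $u_i$ and $u_{i+1}$ therefore lie in $\langle b\rangle$, and they commute with $c$. So $\rho_i$ acts trivially, with section $c$ above $u_i$ and $u_{i+1}$, and $e$ elsewhere. Finally, $C_n(t,c)=\rho_2\rho_4\cdots\rho_{n-1}$ has section $c$ at every point that is not above $u_1=1$.
\end{proof}

\begin{prop}\label{prop: growth}
The inverted orbits for the ladder group grow linearly. In particular, $W$ has exponential growth.
\end{prop}
\begin{proof}
Define elements of $\Gamma_0$ by $t_0=t$, $c_0=c$ and
\[
t_k\coloneqq T_{n_k}(t_{k-1},c_{k-1}),\qquad c_k\coloneqq C_{n_k}(t_{k-1},c_{k-1}).
\]
Let $Z_k\coloneqq L_{n_1}^*\times\cdots\times L_{n_k}^*\subseteq X_k$.

\textbf{Claim 1:} \emph{The elements $t_k$ and $c_k$ fix each $x\in Z_k$, with $t_k[x]=t^{\pm1}$ and $c_k[x]=c$.}

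For $k=1$ this is Lemma \ref{lem: one level}. Assume it for $k-1$, and let $x\in Z_{k-1}$. Write $T=T_{n_k}(t,c)$ and $C=C_{n_k}(t,c)$. Taking the section at $x$ is a homomorphism on the stabilizer of $x$. Since $btb=t^{-1}$ and $bcb=c$, the pair $(t_k[x],c_k[x])$ is either $(T,C)$ or $(bTb,bCb)$. The letter $b$ preserves $L_{n_k}^*$ and has trivial sections on it. So the claim follows from Lemma \ref{lem: one level} in both cases.

\textbf{Claim 2:} \emph{There is a constant $K$ such that $|t_k|\le K|Z_k|$ for all $k$.}

We have $N_k=\prod_{j\le k}2n_j$. As $T_n$ and $C_n$ have at most $6n$ symbols, both $|t_k|$ and $|c_k|$ are at most $2\cdot3^kN_k$. We insert this bound for $c_{k-1}$ into the inequality $|t_k|\le2n_k|t_{k-1}|+2|c_{k-1}|$, and obtain
\[
\frac{|t_k|}{N_k}\le\frac{|t_{k-1}|}{N_{k-1}}+\frac{2\cdot3^{k-1}}{n_k}.
\]
The series $\sum_k3^k/n_k$ converges, so $|t_k|/N_k$ is bounded. Also, $|Z_k|/N_k=\prod_{j\le k}(1-3/n_j)$ is bounded away from $0$. This proves the claim.

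Let $s_1\cdots s_m$ be the reduced word of $t_k$. By Claim 1, each $x\in Z_k$ collects a letter from $P$ while it is read. Hence $xs_1\cdots s_i=(p_1,\ldots,p_k)$ for some $i$, which means that $x$ is the projection to $X_k$ of $o(s_1\cdots s_i)^{-1}$. The inverted orbit of this word thus has at least $|Z_k|\ge m/K$ points. Since $|Z_k|\to\infty$, inverted orbits grow linearly, and Lemma \ref{lem: inverted} applies.
\end{proof}

\section{Entropy of the sections}\label{sec: entropy}

In this section we prove the following estimate, which holds for any sequence of blocks.

\begin{prop}\label{prop: entropy}
Let $G$ be the group associated with a sequence of blocks. Let $r,M\ge1$ be integers such that $w^M=e$ for all $w\in G$ with $|w|\le r$, and put $k\coloneqq64M^2r^5$. Let $\mu$ be a finitely supported probability measure on $G$ with
\[
\delta\coloneqq\sum_{|w|>r}\mu(w)|w|\le1.
\]
Then $H(\mu^{*n})\le4(\delta+1/r)\,n+7N_k^2$ for every $n\ge1$.
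\end{prop}

We lift $\mu$ to $\Gamma$ by choosing for each element of $G$ a preimage of the same length, and we keep the name $\mu$ for the lift. Its first moment is at most $r+\delta\le2r$. Throughout the section we work in the block $X_k$, whose marked points we denote by $p$ and $q$.

\subsection{The height function}

Define $\eta:X_k\to[0,1]$ by $\eta(p)\coloneqq0$ and, at all other points,
\[
\eta(y_1,\ldots,y_k)\coloneqq\frac1k\max\{i\mid y_i\ne p_i\}.
\]
Note that $\eta(q)=1$. The next lemma expresses that $p$ and $q$ are separated by $k$ cuts of bounded size.

\begin{lem}\label{lem: height}
For every $g\in\Gamma$ we have
\[
\|\eta^g-\eta\|_\infty\le|g|/k,\qquad\|\eta^g-\eta\|_1\le2|g|,\qquad\|\eta^g-\eta\|_2\le|g|\sqrt{2/k}.
\]
\end{lem}
\begin{proof}
The third inequality follows from the first two, and it suffices to prove these for a letter $s$. If $s\in P$, then $\eta^s=\eta$, because $s$ fixes every $p_i$.

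Let $s\in Q$. It acts on the first coordinate $i$ with $y_i\ne q_i$. The height changes only if $y_j=p_j$ for all $j>i$ and exactly one of $y_i$ and $y_is$ equals $p_i$. For each $i$ there are at most two such points. Since $y_j=q_j\ne p_j$ for $j<i$, their height changes between $(i-1)/k$ and $i/k$.
\end{proof}

\subsection{Passages between the marked points}

We let every point carry a charge in $[0,1]$. The charge is set to $1$ when the point collects a letter from $P$, and to $0$ when it collects a letter from $Q$. We record the charges by position, as a function $f:X_k\to[0,1]$. Thus a letter $s$ turns $f$ into the function $R_sf$ given by
\[
R_sf(xs)\coloneqq\begin{cases}1&\text{if }s\in P\text{ and }x=p,\\0&\text{if }s\in Q\text{ and }x=q,\\f(x)&\text{otherwise.}\end{cases}
\]
The charge \emph{delivered} by $s$ is $D(f,s)\coloneqq f(q)$ if $s\in Q$, and $D(f,s)\coloneqq0$ if $s\in P$. For a word $w=s_1\cdots s_m$, put $f_0=f$ and $f_i=R_{s_i}f_{i-1}$, and define
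\[
R_wf\coloneqq f_m,\qquad D(f,w)\coloneqq\sum_{i=1}^mD(f_{i-1},s_i).
\]
Both depend affinely on $f$. For $g\in\Gamma$, we define $R_g$ and $D(f,g)$ using the reduced word of $g$. Only the points that collect a letter can change their charge, so
\begin{equation}\label{eq: few changes}
R_wf\text{ and }f^{w^{-1}}\text{ differ at no more than $m$ points.}
\end{equation}

\begin{lem}\label{lem: delivered}
For every word $w$ and every $f:X_k\to[0,1]$, we have $\|w\|_k\le2D(f,w)+2N_k$.
\end{lem}
\begin{proof}
Consider the sequence of letters collected by a point $x$. Let $j$ be the number of times that a letter from $P$ is directly followed by one from $Q$ in this sequence. Then $x$ delivers a total charge of at least $j$. The sequence splits into at most $2j+2$ runs of letters from the same factor, so $|w[x]|\le2j+2$. Now sum over $x$.
\end{proof}

\begin{lem}\label{lem: flow}
For $g\in\Gamma$ and $f:X_k\to[0,1]$, the quantity $J(f,g)\coloneqq D(f,g)+\langle R_gf-f,\eta\rangle$ satisfies
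\[
J(f,g)\le|g|\qquad\text{and}\qquad J(f,g)\le\langle f,\eta^g-\eta\rangle+|g|^2/k.
\]
\end{lem}
\begin{proof}
Since $\eta(p)=0$ and $\eta(q)=1$, every letter $s$ satisfies $\langle R_sf,\eta\rangle=\langle f,\eta^s\rangle-D(f,s)$. Summing along the reduced word $g=s_1\cdots s_m$ gives
\begin{equation}\label{eq: J}
J(f,g)=\sum_{i=1}^m\langle f_{i-1},\eta^{s_i}-\eta\rangle.
\end{equation}
The function $\eta^{s_i}-\eta$ has sum zero and $\ell^1$-norm at most $2$. So each term is at most $1$, which proves the first inequality.

For the second, replace $f_{i-1}$ by $f^{(s_1\cdots s_{i-1})^{-1}}$ in \eqref{eq: J}. By \eqref{eq: few changes} and Lemma \ref{lem: height}, each term changes by at most $m/k$. The new terms are $\langle f,\eta^{s_1\cdots s_i}-\eta^{s_1\cdots s_{i-1}}\rangle$, and their sum is $\langle f,\eta^g-\eta\rangle$.
\end{proof}

\subsection{The stationary charge}

The map $\sum_g\mu(g)R_g$ sends the cube $[0,1]^{X_k}$ continuously into itself. From now on, $f$ denotes one of its fixed points.

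\begin{lem}\label{lem: energy}
We have $\sum_g\mu(g)\|f^g-f\|_2\le2\sqrt{2r}$.
\end{lem}
\begin{proof}
By \eqref{eq: few changes}, $\|R_gf\|_2^2\le\|f\|_2^2+|g|$. Since $f$ is the mean of the vectors $R_gf$, we get
\[
\sum_g\mu(g)\|R_gf-f\|_2^2=\sum_g\mu(g)\|R_gf\|_2^2-\|f\|_2^2\le2r.
\]
Using \eqref{eq: few changes} again, $\|f^g-f\|_2=\|f-f^{g^{-1}}\|_2\le\|f-R_gf\|_2+\sqrt{|g|}$. By the Cauchy--Schwarz inequality, each of the last two terms has mean at most $\sqrt{2r}$.
\end{proof}

Periodicity is used only in the following lemma.

\begin{lem}\label{lem: rate}
We have $\sum_g\mu(g)D(f,g)\le\delta+1/r$.
\end{lem}
\begin{proof}
Suppose that $|g|\le r$. Then $g^M$ acts trivially on $X$, and hence on $X_k$. The average $\bar f\coloneqq\frac1M\sum_{j=0}^{M-1}f^{g^j}$ is $g$-invariant, so it is orthogonal to $\eta^g-\eta$. Moreover $\|f-\bar f\|_2\le M\|f^g-f\|_2$. By Lemma \ref{lem: height},
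\[
\langle f,\eta^g-\eta\rangle=\langle f-\bar f,\eta^g-\eta\rangle\le Mr\sqrt{2/k}\;\|f^g-f\|_2.
\]
Since $f$ is a fixed point, $D(f,g)$ and $J(f,g)$ have the same mean. We apply the first bound of Lemma \ref{lem: flow} when $|g|>r$, and the second when $|g|\le r$. Together with Lemma \ref{lem: energy}, this gives
\[
\sum_g\mu(g)D(f,g)\le\delta+\frac{r^2}{k}+4Mr\sqrt{\frac rk}.
\]
For $k=64M^2r^5$, each of the last two terms is at most $1/(2r)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop: entropy}}

\begin{proof}
Let $g_1,g_2,\ldots$ be independent with law $\mu$, and let $w_n$ be the concatenation of the reduced words of $g_1,\ldots,g_n$. The maps $R_g$ are affine and $g_{i+1}$ is independent of $w_i$, so $\E R_{w_i}f=f$ for all $i$. As $D(\cdot,g)$ is also affine,
\[
\E D(f,w_n)=\sum_{i=0}^{n-1}\E D(R_{w_i}f,g_{i+1})=n\sum_g\mu(g)D(f,g).
\]
Lemmas \ref{lem: delivered} and \ref{lem: rate} give $\E\|w_n\|_k\le2(\delta+1/r)n+2N_k$. Since $\log7<2$, Lemma \ref{lem: coding} yields
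\[
H(\pi(w_n))\le\log(N_k!)+4(\delta+1/r)n+6N_k\le4(\delta+1/r)n+7N_k^2.\qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{thm: main} and \ref{thm: lower}}\label{sec: proofs}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $W$ be the ladder group. It is generated by the images of $a,b,c,z$, and we saw in Section \ref{sec: setup} that it is residually finite, periodic and of exponential growth. Let $\mu$ satisfy \eqref{eq: logstar}. We will apply Proposition \ref{prop: entropy} to truncations of $\mu$ at well-chosen scales.

Let $K_r$ be the constant $7N_k^2$ of Proposition \ref{prop: entropy} for $M=M_r$, as given by Proposition \ref{prop: periodic}. Since $N_k\le\exp(O(k^3))$, we have $K_r\le\exp\exp\exp(O(r^3))$. Put $r_1\coloneqq2$ and $r_{j+1}\coloneqq r_jK_{r_j}$. Then $r_{j+1}\ge7r_j$, and there is a constant $\kappa$ such that $\log^*r_{j+1}\le\kappa j$ for all $j$. Define
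\[
\varepsilon_j\coloneqq\sum_{|g|>r_j}\mu(g)\min\{|g|,r_{j+1}\}.
\]

\textbf{Claim:} $\liminf_{j\to\infty}\varepsilon_j=0$.

The sequence $r_{j+1}/j$ at least doubles at each step. So an element $g$ with $r_i<|g|\le r_{i+1}$ satisfies
\[
\sum_{j=1}^i\frac{\min\{|g|,r_{j+1}\}}{j}=\frac{|g|}{i}+\sum_{j=1}^{i-1}\frac{r_{j+1}}{j}\le\frac{5|g|}{i}\le\frac{5\kappa|g|}{\log^*|g|}.
\]
Hence $\sum_j\varepsilon_j/j<\infty$ by \eqref{eq: logstar}, and the claim follows.

From now on, $j$ runs along a subsequence on which $\varepsilon_j\le1$ and $\varepsilon_j\to0$. Let $\mu_j$ be obtained from $\mu$ by moving the mass of all elements of length greater than $r_{j+1}$ to the identity. Then $\|\mu-\mu_j\|_1\le2\varepsilon_j/r_{j+1}$, and so
\begin{equation}\label{eq: truncation}
\|\mu^{*m}-\mu_j^{*m}\|_1\le2\varepsilon_j\quad\text{for all }m\le r_{j+1}.
\end{equation}
We apply Proposition \ref{prop: entropy} to $\mu_j$ with $r=r_j$ and $n=r_{j+1}$. Here $\delta\le\varepsilon_j$, and we get $H(\mu_j^{*n})\le(4\varepsilon_j+5/r_j)n$. Consequently there is $0\le m_j<r_{j+1}$ such that
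\[
H(\mu_j^{*(m_j+1)})-H(\mu_j^{*m_j})\le4\varepsilon_j+5/r_j.
\]
Fix $g$ in the support of $\mu$. For large $j$ we have $\mu_j(g)\ge\mu(g)>0$, so \eqref{eq: pinsker} and \eqref{eq: truncation} give $\|g\mu^{*m_j}-\mu^{*(m_j+1)}\|_1\to0$. If $F$ is a bounded $\mu$-harmonic function and $x\in W$, then
\[
|F(xg)-F(x)|\le\|F\|_\infty\,\big\|g\mu^{*m_j}-\mu^{*(m_j+1)}\big\|_1\longrightarrow0.
\]
Thus $F$ is invariant under right multiplication by the support of $\mu$, and it is constant on the subgroup that the support generates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: lower}]
The last two sentences of the theorem follow from Proposition \ref{prop: growth} and Lemma \ref{lem: inverted}. For the main statement we verify the hypothesis of Lemma \ref{lem: transient}.

There are $\kappa>0$ and arbitrarily long words $s_1\cdots s_n$ whose inverted orbit has at least $\kappa n$ points. If $i$ is the last index at which one of these points occurs, then $os_{i+1}\cdots s_j\ne o$ for $i<j\le n$. Extend each word periodically, shift it by a uniformly chosen amount, and take a weak limit along a subsequence. We obtain a stationary random sequence $(s_i)_{i\in\Z}$ in $S_B$ for which the event
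\[
E\coloneqq\{os_1\cdots s_j\ne o\text{ for all }j\ge1\}
\]
has probability at least $\kappa$. Indeed, $E$ is a decreasing intersection of cylinder events, each of probability at least $\kappa$.

Put $\gamma_i\coloneqq os_1\cdots s_i$. For every non-negative function $u$ on $X\times B$ and every $m\ge1$, we claim that
\begin{equation}\label{eq: transport}
\sum_{i\ge0}\E\big[\mathbf 1_E\,u(\gamma_i,s_{i+1}\cdots s_{i+m})\big]\le\E\sum_{x\in X}u(x,s_1\cdots s_m).
\end{equation}
By stationarity, the $i$-th term equals $\E[\mathbf 1_{E_i}u(x_i,s_1\cdots s_m)]$, where $x_i=os_{1-i}\cdots s_0$ and $E_i=\{os_{1-i}\cdots s_j\ne o\text{ for all }j>-i\}$. If $i<i'$ and $x_i=x_{i'}$, then $os_{1-i'}\cdots s_{-i}=o$, so $E_{i'}$ fails. The points $x_i$ for which $E_i$ holds are therefore distinct, and \eqref{eq: transport} follows.

Let $\nu_j$ be the law of $s_1\cdots s_{2^j}$. Given a finitely supported $f:X\to\R$, put $F(i)\coloneqq\E[\mathbf 1_Ef(\gamma_i)]$. By Jensen's inequality and \eqref{eq: transport},
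\[
\sum_{i\ge0}F(i)^2\le\|f\|_2^2,\qquad\sum_{i\ge0}\big(F(i+2^j)-F(i)\big)^2\le\mathcal E_{\nu_j}(f).
\]
So the averages $F_j\coloneqq2^{-j}\sum_{0\le i<2^j}F(i)$ tend to $0$ and satisfy $|F_{j+1}-F_j|^2\le2^{-j}\mathcal E_{\nu_j}(f)$. Also $F_0=\P(E)f(o)$. With $\omega_j\coloneqq(j+2)\log^2(j+2)$, the Cauchy--Schwarz inequality gives
\[
\kappa^2f(o)^2\le\Big(\sum_{j\ge0}\omega_j^{-1}\Big)\sum_{j\ge0}\omega_j2^{-j}\mathcal E_{\nu_j}(f).
\]
Lemma \ref{lem: transient} now applies to $\nu\coloneqq\sum_{s\in S_B}\delta_s+\sum_j\omega_j2^{-j}(\nu_j+\check\nu_j)$, where $\check\nu_j(g)=\nu_j(g^{-1})$. The moment condition holds because $\nu_j$ is supported in the ball of radius $2^j$ and $\sum_j\omega_j(j+1)^{-2-\varepsilon}<\infty$.
\end{proof}

\section{Groups of subexponential growth}\label{sec: subexp}

To prove Theorem \ref{thm: subexp} we alternate two kinds of blocks. The first shortens all words by a fixed factor. The second is arbitrarily large, and can be crossed at a bounded cost in energy.

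\subsection{A contracting block}

For $x\in\{b,c,d\}$, let $K_x\coloneqq\{0,1,2\}$ be the following block, with $p=0$ and $q=2$. The letter $a$ exchanges $1$ and $2$, the letter $x$ acts trivially, and the other two letters of $Q$ exchange $0$ and $1$. Put $K\coloneqq K_b\times K_c\times K_d$. The next lemma is an adaptation of Grigorchuk's contraction argument \cite{Gri84}.

\begin{lem}\label{lem: contraction}
For every $g\in\Gamma$ we have $\|g\|_K\le\frac{11}{12}|g|+10$.
\end{lem}
\begin{proof}
Some $x\in\{b,c,d\}$ occurs at least $(|g|-1)/6$ times in the reduced word of $g$. We compute the sections one level at a time, by distributing the letters and then reducing. An elementary reduction lowers the total length by at least one, and the number of letters $x$ by at most two.

Let $\theta$ be the length saved before the level $K_x$. At that moment we have at most $9$ reduced words, which contain at least $(|g|-1)/6-2\theta$ letters $x$ in total. All but at most $18$ of these stand between two letters from $P$. Since $x$ fixes $p$ in $K_x$, those two letters are collected in succession by the same point. So the length $\theta'$ saved at the level $K_x$ is at least $(|g|-1)/6-2\theta-18$. It follows that $\theta+\theta'\ge|g|/12-10$.
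\end{proof}

\subsection{Blocks that contain a binary tree}

Write $S_0\coloneqq\{a,b,c,d\}$.

\begin{lem}\label{lem: tree}
There is an integer $C\ge1$ with the following property. For every power of two $m\ge2$, there are a block $Y=K\times Y'$, a set $Z\subseteq Y$ of size $m$ and a map $\sigma:\Gamma_0\to\Gamma_0$ such that:
\begin{enumerate}
\item for every $g\in\Gamma_0$ we have $|\sigma(g)|\le Cm|g|$, $Z\sigma(g)=Z$, and $\sigma(g)[y]=g$ for all $y\in Z$;
\item every $f:Y\to\R$ satisfies $\big|f(p)-\frac1m\sum_{y\in Z}f(y)\big|^2\le C\sum_{s\in S_0}\|f^s-f\|_2^2$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Y'\coloneqq I_{18m+1}$, with $p=0$, $q=18m$, and $a,b$ acting by \eqref{eq: segment}. For $1\le i<m$, let $c$ exchange $6i$ with $12i+2$ and $6i+1$ with $12i+3$, and let it fix all other points. Then $c$ commutes with $b$ and fixes every point $y\ge12m$. Put $Z'\coloneqq\{6i\mid m\le i<2m\}$, and define
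\[
\sigma'(a)\coloneqq(ab)^{9m-3}a,\qquad\sigma'(s)\coloneqq(ba)^{3m}\cdot(sa)^{3m+3}s\cdot(ab)^{3m}\quad\text{for }s\in\{b,d\}.
\]

Let $y\in Z'$. Under $\sigma'(a)$ it moves down to $0$, collects $a$, and moves up to $18m-6-y\in Z'$. Under $\sigma'(s)$, the first factor takes it to $y+6m$. The second factor takes it up to $q$, where it collects $s$, and then down to $24m-6-y$. During this stage it stays in $[12m,18m]$, where $d$ acts as $b$. The third factor takes it to $18m-6-y$. So for $s\in\{a,b,d\}$, the element $\sigma'(s)$ preserves $Z'$, has section $s$ on it, and has length at most $25m$.

Write each $g\in\Gamma_0$ as a word of length at most $2|g|$ in $a,b,d$, and define $\sigma'(g)$ by substitution. Let $p_K$ be the marked point of $K$ fixed by $P$. By \eqref{eq: cocycle} and Lemma \ref{lem: lift}, the set $Z\coloneqq\{p_K\}\times Z'$ and the map $\sigma\coloneqq\lambda_K\circ\sigma'$ satisfy (1).

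For (2), put $v_i\coloneqq(p_K,6i)$ for $0\le i<2m$, so that $v_0=p$. For $i\ge1$, the points $6i$ and $6\lfloor i/2\rfloor$ are at distance at most $6$ in the Schreier graph of $Y'$. By Lemma \ref{lem: lift}, the points $v_i$ and $v_{\lfloor i/2\rfloor}$ are then at a bounded distance in that of $Y$. The degrees are bounded, so each edge lies on boundedly many paths of bounded length. Hence there is a constant $C'$, independent of $m$, such that
\[
\Sigma\coloneqq\sum_{i=1}^{2m-1}\big(f(v_i)-f(v_{\lfloor i/2\rfloor})\big)^2\le C'\sum_{s\in S_0}\|f^s-f\|_2^2.
\]
Averaging along the branches of this binary tree gives
\[
\frac1m\sum_{y\in Z}f(y)-f(p)=\sum_{j=0}^{\log_2m}2^{-j}\sum_{2^j\le i<2^{j+1}}\big(f(v_i)-f(v_{\lfloor i/2\rfloor})\big).
\]
By the Cauchy--Schwarz inequality, the square of this sum is at most $2\Sigma$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm: subexp} and Corollary \ref{cor: no characterization}}

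\begin{proof}[Proof of Theorem \ref{thm: subexp}]
Let $C$ be given by Lemma \ref{lem: tree}. We choose powers of two $m_k\ge4$ such that the products $V_k\coloneqq m_1\cdots m_k$, with $V_0=1$, satisfy
\begin{equation}\label{eq: scales}
\psi\big((2C)^kV_k\big)\le4^{-k}V_k\quad\text{for all }k\ge1.
\end{equation}
To do so, given $V_{k-1}$, pick $R\ge4(2C)^kV_{k-1}$ with $\psi(R)\le\frac12(8C)^{-k}R$, and let $m_k$ be the largest power of two with $(2C)^kV_k\le R$. Then $R<2(2C)^kV_k$, and \eqref{eq: scales} holds because $\psi$ is non-decreasing.

Let $Y_k$, $Z_k$ and $\sigma_k$ be given by Lemma \ref{lem: tree} for $m=m_k$, and let $G=\Z/2\Z\wr_XB$ be the group associated with $(Y_k)_{k\ge1}$. By Lemma \ref{lem: contraction} and \eqref{eq: cocycle}, for each $k$ there is a constant $C_k$ such that $\|g\|_k\le(11/12)^k|g|+C_k$ for all $g\in\Gamma$. The counting bound of Lemma \ref{lem: coding} then shows that $G$ has subexponential growth.

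For $s\in S_0$ and $k\ge0$, put $g_{k,s}\coloneqq\sigma_1\circ\cdots\circ\sigma_k(s)$. Thus $g_{0,s}=s$ and $|g_{k,s}|\le C^kV_k$. Let $\nu$ be the image in $B$ of the measure
\[
\sum_{k\ge0}\frac{2^k}{V_k}\sum_{s\in S_0}\big(\delta_{g_{k,s}}+\delta_{g_{k,s}^{-1}}\big).
\]
Its $k$-th term has at most $8$ atoms, with the weight $2^k/V_k\le2^{-k}$. So $\nu$ is finite, and the measure $\mu$ built from it in Lemma \ref{lem: transient} has finite entropy. For any word length on $G$, the image of $g_{k,s}^{\pm1}$ has length at most $(2C)^kV_k$ when $k$ is large. Hence $\mu$ has a finite $\psi$-moment by \eqref{eq: scales}.

It remains to verify the inequality required in Lemma \ref{lem: transient}. Let $f_0=f$ be a finitely supported function on $X$. Using $X^{(k-1)}=Y_k\times X^{(k)}$, define $f_k$ on $X^{(k)}$ by
\[
f_k(x)\coloneqq\frac1{m_k}\sum_{y\in Z_k}f_{k-1}(y,x).
\]
Let $g\in\Gamma_0$. By Item (1) of Lemma \ref{lem: tree}, $f_k(xg)-f_k(x)$ is the average of $f_{k-1}^{\sigma_k(g)}-f_{k-1}$ over $Z_k\times\{x\}$. So $\|f_k^g-f_k\|_2^2\le m_k^{-1}\|f_{k-1}^{\sigma_k(g)}-f_{k-1}\|_2^2$, and by induction
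\[
\|f_k^s-f_k\|_2^2\le V_k^{-1}\|f^{g_{k,s}}-f\|_2^2\quad\text{for }s\in S_0.
\]
Now apply Item (2) to the function $y\mapsto f_k(y,o^{(k+1)})$ on $Y_{k+1}$. A letter that moves $y$ has a trivial section at $y$, so we obtain
\[
\big|f_k(o^{(k)})-f_{k+1}(o^{(k+1)})\big|^2\le C\sum_{s\in S_0}\|f_k^s-f_k\|_2^2\le\frac C{V_k}\sum_{s\in S_0}\|f^{g_{k,s}}-f\|_2^2.
\]
The number $f_k(o^{(k)})$ is an average of $f$ over $V_k$ distinct points, so it tends to $0$. We sum over $k$, using the Cauchy--Schwarz inequality with the weights $2^k$, and get $f(o)^2\le2C\mathcal E_\nu(f)$. By Lemma \ref{lem: transient}, the measure $\mu$ is symmetric and non-degenerate, and its Poisson boundary is non-trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: no characterization}]
If $\liminf\psi(r)/r>0$, a finite $\psi$-moment implies a finite first moment. The group of Theorem \ref{thm: main} then has exponential growth and carries no measure of the required kind. If $\liminf\psi(r)/r=0$, the group of Theorem \ref{thm: subexp} has subexponential growth and carries such a measure, which is symmetric, non-degenerate and of finite entropy.
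\end{proof}

\end{document}
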